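\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\newcommand{\HHom}{\mathcal{H}om}
\newcommand{\EEnd}{\mathcal{E}nd}
\newcommand{\EExt}{\mathcal{E}xt}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\ki}{\mathcal{I}}
\newcommand{\km}{\mathcal{M}}
\newcommand{\kn}{\mathcal{N}}
\newcommand{\ks}{\mathcal{S}}
\newcommand{\ka}{\mathcal{A}}
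\newcommand{\kd}{\mathcal{D}}
\newcommand{\kh}{\mathcal{H}}
\newcommand{\kv}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\ot}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ov}{\overline}

\begin{document}

\title[Non-reduced deformations of vector bundles]{Components and non-reduced
structure of the stack of vector bundles on a del Pezzo surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the irreducible components of the stack of all vector bundles, of
any rank, on a complex del Pezzo surface, together with their generic scheme
structure.

-- The components are indexed by the Harder--Narasimhan types that satisfy a
condition on the ranks and a vanishing condition on pairs of factors.

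-- At a general point of a component, the deformation space is the product of
a smooth germ and of $\{\eta_1^2=\cdots=\eta_\ell^2=0\}$, where $\ell$ is the
number of singular points of the Harder--Narasimhan factors. So every
multiplicity is a power of $2$.

-- When the surface is deformed to a non-commutative one, the equations become
$\eta_i(\eta_i+\hbar)=0$. So a component of multiplicity $2^\ell$ is the limit
of $2^\ell$ smooth branches.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a del Pezzo surface over $\C$, and $\km$ the stack of all vector
bundles on $X$. For a bundle $E$, let $R_E$ be the complete local ring of the
base of its semi-universal deformation. Str\o mme \cite{st} found unstable
bundles of rank 2 on $\PP_2$ which fill non-reduced components of $\km$. We
determine all the components of $\km$, and the ring $R_E$ at a general point
of each of them.

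\medskip

{\em Notation:} $K$ is the canonical bundle of $X$, and $D\in|-K|$ is a fixed
smooth curve, which has genus one. The slope of a torsion free sheaf $V$ is
$\mu(V)=c_1(V)\cdot D/\rk(V)$, and (semi)stability always refers to $\mu$. We
write $\ov V=V^{**}$.

\subsection{Non-reduced deformations of vector bundles}

\subsubsection{The questions}
Starting from Str\o mme's example, Dr\'ezet \cite[1.1.1]{dr} raises three
problems about a sheaf whose deformation space is not reduced:
\begin{enumerate}
\item[(i)] to find the tangent space of the reduced deformation space;
\item[(ii)] to recognise the families that are induced from it;
\item[(iii)] to explain where the nilpotents come from.
\end{enumerate}
For certain sheaves on a double curve he proposes an answer to (iii): the
curve can be deformed, and the moduli space is then a limit of spaces with two
components. No such explanation is given there for bundles on $\PP_2$, which
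is a rigid variety. We answer the three questions at a general point of every
component of $\km$. The first step is to find these components.

\subsubsection{Types}\label{types}
The stack of semistable sheaves on $X$ is smooth, so its connected components
are irreducible. (On $\PP_2$ they are determined by the Chern character
\cite{hl}.) In rank at least 2, the general sheaf of a component is locally
free. In rank 1 it is $L\ot\ki_Y$, where $L$ is a line bundle and $Y$ is a
general finite set.

A {\em type} is a sequence $\tau=(\ks_1,\ldots,\ks_k)$ of such components, with
strictly decreasing slopes, such that the general sheaf of $\ks_1$ is locally
free. Let $r_j$ be the rank of the general sheaf of $\ks_j$, let $\ell_j$ be
the number of its singular points, and put $\ell(\tau)=\sum\ell_j$. Thus
$\ell_1=0$, and $\ell_j=0$ if $r_j\geq2$.

Let $\km_\tau$ be the stack of bundles $E$ with a filtration
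\[0=F_0\subset F_1\subset\cdots\subset F_k=E,\qquad E_j=F_j/F_{j-1}\in\ks_j .\]
This is the Harder--Narasimhan filtration of $E$. The stack $\km_\tau$ is
smooth and irreducible. For general $E\in\km_\tau$ we have
$E_j=\ov E_j\ot\ki_{Z_j}$, where the $Z_j$ are disjoint sets of $\ell_j$
points. Put $Z=\bigcup Z_j$ and $Z_{k+1}=\emptyset$. For $i<j$ put
\[W_{ij}=\ov E_i\ot\ov E_j^{\,*}\ot\ki_{Z_{ij}},\qquad
Z_{ij}=\begin{cases}Z_i\cup Z_j\cup Z_{j+1}&\text{if }j=i+1,\\
Z_i\cup Z_{j+1}&\text{if }j>i+1.\end{cases}\]
We say that $\tau$ is {\em admissible} if
\begin{enumerate}
\item[(A)] $r_{j-1}=1$ whenever $\ell_j>0$, and
\item[(B)] for general $E\in\km_\tau$, $H^1(W_{ij}\ot K)=0$ for all $i<j$.
\end{enumerate}
Condition (B) does not involve the extension classes of $E$. Each $W_{ij}$ is
a tensor product of two general semistable sheaves.

\subsubsection{The components and their equations}
Our main results are the following.

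\begin{mainthm}\label{thA}
The irreducible components of $\km$ are the closures of the $\km_\tau$, for
$\tau$ admissible.
\end{mainthm}

\begin{mainthm}\label{thB}
Let $\tau$ be admissible, $\ell=\ell(\tau)$, and $E\in\km_\tau$ general.

{\bf 1 --} For some $N$ we have
\[R_E\simeq\C[[t_1,\ldots,t_N,\eta_1,\ldots,\eta_\ell]]/
(\eta_1^2,\ldots,\eta_\ell^2).\]
In particular $\km$ has multiplicity $2^\ell$ along the closure of $\km_\tau$.

{\bf 2 --} A deformation of $E$ over a local Artin algebra is induced from
$(R_E)_{\rm red}$ if and only if the Harder--Narasimhan filtration of $E$
extends to it with flat quotients. The tangent space of $(R_E)_{\rm red}$ is
the kernel of $\Ext^1(E,E)\to\bigoplus_j\Ext^1(F_j,E/F_j)$, and has
codimension $\ell$.
\end{mainthm}

This answers (i) and (ii). It also shows that the algebras
$\C[\eta_1,\ldots,\eta_\ell]/(\eta_1^2,\ldots,\eta_\ell^2)$ are the only Artin
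algebras that occur, up to a smooth factor, as deformation rings of bundles on
$X$ (corollary \ref{artin}). For example $\C[\eta]/(\eta^3)$ never occurs. So
Murphy's law in the sense of Vakil \cite{va} fails for $\km$, although no
stability condition and no bound on the rank is imposed.

\subsubsection{Deformations of the surface}\label{quant}
To answer (iii) we deform $X$ in a non-commutative direction. A {\em
quantization} of $X$ is a sheaf $\ko_\hbar$ of flat, $\hbar$-adically complete
$\C[[\hbar]]$-algebras for the classical topology, with
$\ko_\hbar/\hbar\ko_\hbar=\ko_X$, whose commutator is given to first order by
a non-zero holomorphic Poisson structure $\sigma\in H^0(K^{-1})$. On $\PP_2$,
or on any toric $X$, an example is the product
$f*g=\sum_n\frac{\hbar^n}{n!}\,\partial_1^nf\,\partial_2^ng$, where
$\partial_1,\partial_2$ generate the torus action. (In general, every $\sigma$
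has an algebroid quantization \cite{ch}, which comes from a sheaf of algebras
because $H^2(\ko_X)=0$.) Let $R_E^\hbar$ be the semi-universal
$\C[[\hbar]]$-algebra for the deformations of $E$ as a locally free left
$\ko_\hbar$-module. Then $R_E^\hbar/(\hbar)=R_E$.

\begin{mainthm}\label{thC}
Fix a quantization of $X$. For $\tau$ admissible and $E\in\km_\tau$ general,
\[R_E^\hbar\simeq\C[[\hbar,t_1,\ldots,t_N,\eta_1,\ldots,\eta_\ell]]/
\big(\eta_1(\eta_1+\hbar),\ldots,\eta_\ell(\eta_\ell+\hbar)\big).\]
\end{mainthm}

So the deformation space becomes a reduced union of $2^\ell$ branches, each
smooth over $\C[[\hbar]]$. Any two of them meet exactly along the reduced
deformation space of $E$. Thus the mechanism proposed in \cite{dr} for double
curves accounts for every generically non-reduced component of $\km$, and for
its exact multiplicity.

\subsection{The projective plane, and earlier work}\label{plane}

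Suppose that $X=\PP_2$ and that all the factors have rank one, so that
$E_j=\ki_{Z_j}(a_j)$ with $a_1>\cdots>a_k$. Then $\tau$ is admissible if and
only if
\begin{equation}\label{ineq}
\ell_{j-1}+\ell_j+\ell_{j+1}\ \leq\ \binom{a_{j-1}-a_j-1}{2}
\qquad(2\leq j\leq k)
\end{equation}
(cf. \ref{rankone}). Take $k=2$ and $a_1=-a_2=d$, so that $\ell=d^2+c_2$. We
get a component exactly when $\ell\leq\binom{2d-1}2$, and its multiplicity is
$2^{d^2+c_2}$. These are the bundles discussed in \cite[1.2]{dr}.

In rank 2 on $\PP_2$, the list of components and their non-reducedness are due
to Str\o mme \cite{st}. Walter \cite{wa1} classified the components of the
stack of torsion free sheaves of rank 2 on ruled surfaces, and Mizuno
\cite{mi} studied the same problem on K3 surfaces. In arbitrary rank, the
prioritary sheaves on $\PP_2$ with given Chern classes form a smooth
irreducible open substack \cite{hl}, and the classification of all the
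components is one of the motivations of \cite{wa2}. I know of no earlier
classification in arbitrary rank, and of no earlier determination of the rings
of theorems \ref{thB} and \ref{thC}.

Condition (B) plays the role of the vanishing of generic extension groups in
the theory of components of module varieties \cite{cbs}. We make it numerical
for pairs of factors of rank one. For factors of higher rank we leave it in
cohomological form. On $\PP_2$ the groups in question have been computed by
Coskun, Huizenga and Kopper \cite{chk}, for stable factors one of which is
exceptional or has sufficiently divisible Chern character.

Several ideas used below come from elsewhere. The deformation theory of
Harder--Narasimhan filtrations is that of Dr\'ezet and Le Potier \cite{dlp}.
Restriction to an anticanonical curve is a tool of Kuleshov and Orlov
\cite{ko}. Infinitesimal deformations with poles were used by Mukai and Nasu
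\cite{mn} to obstruct curves on threefolds. Theorem \ref{thC} was suggested by
the fact that ideal sheaves of points can become locally free on
non-commutative planes (see for example \cite{ns}).

\subsection{Outline of the paper}

Section 2 collects what we need on extensions, on general semistable sheaves
and on the stacks $\km_\tau$.

In section 3 we prove theorems \ref{thB} and \ref{thC}. For an admissible
type, the filtration of $E$ extends to every deformation of $E$ over
$X\setminus Z$. This reduces the problem to a computation at each point of
$Z$.

In section 4 we construct deformations that destroy a filtration. They are
obtained by elementary modifications along the multiple curves $nD$.

In section 5 we use them to show that every component has an admissible type,
and we give some consequences.

\section{Preliminaries}

\subsection{Deformations of extensions}\label{ext}

We will have to filter bundles by two-term complexes. Let $\ka$ be the class
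of objects $B\in D^b(X)$ such that $\kh^0(B)$ has no non-zero subsheaf of
finite length, $\kh^1(B)$ has finite length, and the other cohomology sheaves
vanish. There are no negative Ext groups between objects of $\ka$. By Serre
duality there are none in degrees greater than 2.

Let $\kd$ be the algebraic stack of perfect complexes on $X$ without negative
self-extensions \cite{li}. It contains $\km$ as an open substack. For
$B\in\ka$ put
\[\epsilon(B)=\dim_B\kd+\chi(B,B).\]
Obstructions lie in $\Ext^2(B,B)$, so $\epsilon(B)\geq0$.

A first order deformation of $B$ has a Koda\"\i ra--Spencer class
$e_B:B\to B[1]$. If a morphism $u:B\to B'$ extends to given first order
deformations, then $e_{B'}\circ u=u[1]\circ e_B$.

\begin{lemma}\label{lemext}
Let $A\to B\to C$ be a distinguished triangle of objects of $\ka$, with
$\Hom(A,C\ot K)=0$. Let $\kv$ be the stack of such triangles near this one.

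{\bf 1 --} The morphism $\kv\to\kd\times\kd$ given by $(A,C)$ is smooth, with
irreducible fibres of dimension $-\chi(C,A)$. In particular any deformations
of $A$ and $C$ over $\C[[t]]$ extend to a deformation of the triangle.

{\bf 2 --} If moreover $\Hom(A,C)=0$, then the morphism $\kv\to\kd$ given by
$B$ is representable and unramified, and
$\epsilon(B)\geq\epsilon(A)+\epsilon(C)+\chi(A,C)$.
\end{lemma}

\begin{proof}
By Serre duality $R\Hom(C,A)$ lies in degrees 0 and 1. Locally on
$\kd\times\kd$ it is therefore computed by a morphism of vector bundles
$H^0\to H^1$, and $\kv=[H^1/H^0]$. This proves {\bf 1}.

Suppose that a deformation $\tilde B$ of $B$ over an Artin algebra fits in two
deformations $\tilde A\to\tilde B\to\tilde C$ and
$\tilde A'\to\tilde B\to\tilde C'$ of the triangle. If $\Hom(A,C)=0$, then
$R\Hom(\tilde A,\tilde C')$ lies in positive degrees. So $\tilde A\to\tilde B$
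factors uniquely through $\tilde A'$, by a morphism which lifts the identity
of $A$ and is thus an isomorphism. This gives the first assertion of {\bf 2}.
Hence $\dim_B\kd\geq\dim_A\kd+\dim_C\kd-\chi(C,A)$, which is the stated
inequality.
\end{proof}

Suppose that $B$ is a successive extension of objects $G_1,\ldots,G_m$ of
$\ka$, the subobject being $G_1$. We call this filtration {\em ordered} if
$\Hom(G_a,G_b)=\Hom(G_a,G_b\ot K)=0$ for $a<b$. In this case, by induction,
\begin{equation}\label{excess}
\epsilon(B)\ \geq\ \sum_a\epsilon(G_a)+\sum_{a<b}\chi(G_a,G_b).
\end{equation}

\subsection{General semistable sheaves}

If $V$ is semistable, then $\Ext^2(V,V)=\Hom(V,V\ot K)^*=0$. This is why the
stack of semistable sheaves is smooth.

\begin{lemma}\label{lemgen}
Let $V$ be a general sheaf in a component of this stack.

{\bf 1 --} If $\rk(V)\geq2$, then $V$ is locally free. If $\rk(V)=1$, then
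$V=L\ot\ki_Y$, with $L$ a line bundle and $Y$ a general finite set.

{\bf 2 --} $V$ is locally free along $D$, and $V_{|D}$ is semistable.
\end{lemma}

\begin{proof}
The case of rank one is clear. Let $r=\rk(V)\geq2$. Assertion {\bf 1} is
standard (cf. \cite{ar}). We have $H^2(\EEnd V)=H^2(\EEnd\ov V)=0$, so the
deformations of $V$ map smoothly to those of its stalks at the singular
points. Such a stalk is the cokernel of an injective $(a+r)\times a$ matrix.
Matrices of non-maximal rank have codimension $r+1\geq3$, so adding a general
constant matrix makes the cokernel locally free.

The conditions in {\bf 2} are open, so it is enough to find one sheaf of the
component which satisfies them. Filter $V$ with torsion free stable factors of
slope $\mu(V)$. By lemma \ref{lemext}, {\bf 1}, the factors can be deformed
independently. So we may assume that $V$ is stable and, by {\bf 1}, locally
free along $D$. In the exact sequence
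\[\Ext^1(V,V)\lra H^1(\EEnd(V_{|D}))\lra\Ext^2(V,V\ot K)\]
the last map is dual to the restriction $\C=\End(V)\to\End(V_{|D})$. Hence the
image of the first map is the traceless part. So the deformations of $V$ map
smoothly to the stack of bundles on $D$ with fixed determinant. In this stack
the semistable bundles are dense.
\end{proof}

We say that a torsion free sheaf $W$ is {\em positive along $D$} if it is
locally free along $D$ and $W_{|D}$ is semistable of positive degree. Then
$H^1(W(mD)_{|D})=0$ for $m\geq0$. So, if $s$ is an equation of $D$,
\begin{equation}\label{surj}
s:H^1\big(W((m-1)D)\big)\lra H^1\big(W(mD)\big)\quad
\text{is surjective for }m\geq0 .
\end{equation}
In particular $H^1(W\ot K)=0$ implies $H^1(W)=0$. A tensor product of
semistable bundles on $D$ is semistable. Hence, by lemma \ref{lemgen}, the
sheaves $W_{ij}$ of a general bundle of any type are positive along $D$.

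\subsection{The Harder--Narasimhan strata}\label{strata}

Let $\tau$ be a type, and $E_a\in\ks_a$. By semistability,
\begin{equation}\label{slope}
\Hom(E_a,\ov E_b)=0\quad(a<b),\qquad\Hom(E_a,\ov E_b\ot K)=0\quad(a\leq b).
\end{equation}
By lemma \ref{lemext}, the stack of filtered sheaves with factors in
$\ks_1,\ldots,\ks_k$ is smooth over $\prod\ks_j$, with non-empty irreducible
fibres. So it is smooth and irreducible, and the factors of its general member
are general and independent.

We call a filtered sheaf {\em ordinary} if
\begin{enumerate}
\item[--] $E_j=\ov E_j\ot\ki_{Z_j}$, where the $Z_j$ are disjoint sets of
$\ell_j$ distinct points;
\item[--] $F_j/F_{j-2}$ is locally free along $Z_j$, for $j\geq2$.
\end{enumerate}
The general member is ordinary. Indeed the second condition is open, and it
means that the extension class of $F_j/F_{j-2}$ has a non-zero image in
$\EExt^1(E_j,E_{j-1})_z$ for all $z\in Z_j$. By \eqref{slope} and Serre
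duality, $H^2(\HHom(E_j,E_{j-1}))=0$, so these local classes can be chosen
freely.

If $E$ is ordinary and $a<b$, then $F_b/F_a$ is locally free outside
$Z_{a+1}$. Near $z\in Z_{a+1}$ it is the direct sum of $\ki_z$ and of a free
module. Since $Z_1=\emptyset$, $E$ is locally free. So $\km_\tau$ is a dense
open substack of the stack of filtered sheaves, and
\[\dim\km_\tau+\chi(E,E)=\epsilon(\tau),\qquad\text{where}\quad
\epsilon(\tau)=\sum_{a<b}\chi(E_a,E_b).\]

The morphism $\km_\tau\to\km$ is injective on points, by uniqueness of the
Harder--Narasimhan filtration. It is representable and unramified by lemma
\ref{lemext}. So it is a monomorphism. A family of bundles over an integral
base has a relative Harder--Narasimhan filtration over a dense open set, and
the first step of the filtration of a bundle is reflexive, hence locally free.
We obtain:

\begin{lemma}\label{lemcomp}
Every irreducible component of $\km$ is the closure of $\km_\tau$ for a unique
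type $\tau$. For this type and for general $E\in\km_\tau$, the morphism
$\km_\tau\to\km_{\rm red}$ is an open immersion near $E$, and
$\epsilon(E)=\epsilon(\tau)$. \qed
\end{lemma}

\section{The equations of the deformation space}

In this section $\tau$ satisfies (A), and $E$ is an ordinary bundle of type
$\tau$ such that $H^1(W_{ij}\ot K)=0$ for all $i<j$. We treat two cases
together:
\begin{enumerate}
\item[--] $\Lambda=\C$, $\hbar=0$ and $\ko_\hbar=\ko_X$;
\item[--] $\Lambda=\C[[\hbar]]$, and $\ko_\hbar$ is a quantization such that
$\sigma$ vanishes at no point of $Z$.
\end{enumerate}
We use the classical topology, which by GAGA changes nothing in the first
case. Let $U=X\setminus Z$.

\subsection{Endomorphisms and the filtration}\label{endo}

Let $\g=\EEnd(E)$. Let $\p\subset\g$ be the sheaf of endomorphisms $\phi$ with
$\phi(F_j)\subset F_j$ for all $j$, and $\n$ the sheaf of those with
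$\phi(F_j)\subset F_{j-1}$. Both are reflexive, hence locally free. Put
$\kn=\n^*$. The trace pairing gives a morphism $\g\to\kn$ with kernel $\p$,
which is surjective on $U$.

On $U$, the bundle $\kn$ has a filtration with factors $\HHom(E_i,E_j)$,
$i<j$, and $\p^*$ has one with factors $\HHom(E_i,E_j)$, $i\leq j$. By
\eqref{slope} and Serre duality,
\begin{equation}\label{van}
H^0(U,\kn)=0,\qquad H^2(X,\p)=0 .
\end{equation}

Let $z\in Z_m$, and let $x,y$ be any local coordinates at $z$. By (A), the
sheaf $V=F_m/F_{m-2}$ has rank 2. On a small bidisc $\Delta_z$ we can choose a
decomposition into free modules, compatible with the filtration,
\begin{equation}\label{split}
E=E_1\oplus\cdots\oplus E_{m-2}\oplus V\oplus E_{m+1}\oplus\cdots\oplus E_k .
\end{equation}
We can also choose a basis of $V$ in which $E_{m-1}$ is spanned by $(x,y)$.
Then $V\to E_m=\ki_z$ is $(u,v)\mapsto vx-uy$. We fix bases of the other
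summands, and so a trivialisation of $E$ on $\Delta_z$.

On $\Delta_z$, the bundle $\n$ is the direct sum of the strictly upper
triangular blocks of $\g$ for \eqref{split} and of $\ko\nu$, where
$\nu\in\EEnd(V)$ is given by $\nu(u,v)=(vx-uy)\cdot(x,y)$. Let
$n_z\in\kn(\Delta_z)$ be the coordinate along $\nu$. The functions
${\rm tr}(\phi\nu)$, for $\phi\in\EEnd(V)$, form the ideal $\ki_z^2$. Hence
\begin{equation}\label{dec}
\kn(\Delta_z)=\im\big(\g(\Delta_z)\big)\oplus\C\,n_z\oplus\C\,xn_z\oplus
\C\,yn_z .
\end{equation}
Cover $\Delta_z^*=\Delta_z\setminus\{z\}$ by the open sets $x\neq0$ and
$y\neq0$. Let $o_z\in H^1(\Delta_z^*,\kn)$ be the class of the cocycle
$n_z/xy$.

\begin{lemma}\label{lemobs}
Let $o\in H^1(U,\kn)$. Suppose that for each $z\in Z$ its restriction to
$\Delta_z^*$ is $\rho_zo_z$, with $\rho_z\in\C$. Then all the $\rho_z$ are
zero, and $o=0$.
\end{lemma}

\begin{proof}
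Let $\n'\subset\n$ be the subsheaf of those $\phi$ such that
$\langle n_z,\phi\rangle$ vanishes at $z$, for all $z\in Z$. Filter it by the
conditions $\phi(F_j)\subset F_{j-d}$, for $d\geq1$. We claim that the $d$-th
factor is $\bigoplus_{j-i=d}W_{ij}$.

This is clear on $U$. Near $z\in Z_m$ the filtration is compatible with the
block decomposition, and three kinds of blocks involve $V$.
\begin{enumerate}
\item[--] For $a<m-1$, the block $\HHom(V,E_a)$ has the subsheaf
$E_a\ot\ov E_m^{\,*}$, with quotient $E_a\ot E_{m-1}^*\ot\ki_z$.
\item[--] For $b>m$, the block $\HHom(E_b,V)$ has the subsheaf
$E_{m-1}\ot E_b^*$, with quotient $\ov E_m\ot E_b^*\ot\ki_z$.
\item[--] The block $\ki_z\nu$ is $E_{m-1}\ot\ov E_m^{\,*}\ot\ki_z$.
\end{enumerate}
So $\ki_z$ appears in position $(i,j)$ exactly when $j=m-1$, or $i=m$, or
$(i,j)=(m-1,m)$. This is the condition $z\in Z_{ij}$, and the claim follows.

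Hence $H^1(\n'\ot K)=0$. It follows that $H^1(\n\ot K)=0$, that is
$H^1(X,\kn)=0$. It also follows that the linear forms
$\phi\mapsto\langle n_z,\phi\rangle(z)$ on $H^0(\n\ot K)$ are independent. Now
consider the Mayer--Vietoris sequence
\[0=H^1(X,\kn)\lra H^1(U,\kn)\lra\bigoplus_{z\in Z}H^1(\Delta_z^*,\kn)
\stackrel{\partial}{\lra}H^2(X,\kn)=H^0(\n\ot K)^* .\]
Up to a non-zero constant, $\partial o_z$ sends $\phi$ to the residue of
$\langle n_z,\phi\rangle/xy$ at $z$, so it is the linear form above. Thus the
$\partial o_z$ are independent. Since $\sum\rho_z\partial o_z=0$, all the
$\rho_z$ vanish, and then $o=0$.
\end{proof}

\subsection{The local model}\label{model}

We can choose the coordinates $x,y$ at $z$, and lift them to sections of
$\ko_\hbar$ on $\Delta_z$, so that
\[xy-yx=\hbar .\]
There is nothing to do if $\Lambda=\C$. Otherwise take Darboux coordinates for
$\sigma$, and any lifts. If $xy-yx=\hbar+\hbar^nw$ with $n\geq2$, replace $y$
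by $y-\hbar^{n-1}v$, where $\partial v/\partial y=w$ modulo $\hbar$. This
increases $n$, and the process converges.

Let $A$ be a local Artin $\Lambda$-algebra with residue field $\C$, and
$\ko_A=\ko_\hbar\ot_\Lambda A$. A {\em deformation} of $E$ over $A$ is a
locally free left $\ko_A$-module $E_A$ lifting $E$. A {\em flag} in $E_A$ is a
chain of submodules of $E_{A|U}$ which lifts the $F_{j|U}$, and which is
locally spanned by initial segments of a basis. Nothing is required at the
points of $Z$.

Let $c=(\alpha,\beta,\eta)\in\mm_A^3$. Put $\xx=x+\alpha$, $\yy=y+\beta$, and
\[f=\yy\xx^{-1}+\eta\,\xx^{-2}\quad\text{on }x\neq0,\qquad
g=\xx\yy^{-1}-\eta\,\yy^{-2}\quad\text{on }y\neq0 .\]
From $\xx\yy^{-1}-\yy^{-1}\xx=-\hbar\,\yy^{-2}$ we get
\begin{equation}\label{key}
gf=1+\eta(\xx\yy^{-1}-\yy^{-1}\xx)\xx^{-2}-\eta^2\yy^{-2}\xx^{-2}
=1-\eta(\eta+\hbar)\,\yy^{-2}\xx^{-2}.
\end{equation}
So the left submodules of $\ko_A^2$ spanned by $(1,f)$ on $x\neq0$ and by
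$(g,1)$ on $y\neq0$ agree on the intersection if and only if
\begin{equation}\label{eq}
\eta(\eta+\hbar)=0 .
\end{equation}
In this case they define a deformation of $E_{m-1}\subset V$ over
$\Delta_z^*$. Adding the other summands of \eqref{split}, we get a flag
$\Phi(c)$ in the free $\ko_A$-module of rank $\rk(E)$ on $\Delta_z$.

Let $E_A$ be a deformation with a flag. A {\em chart} at $z$ consists of a
triple $c$ satisfying \eqref{eq}, called its {\em parameter}, and of a
trivialisation of $E_A$ on $\Delta_z$ which lifts the fixed one and carries
the flag to $\Phi(c)$.

\subsection{Lifting flags and charts}

Let $A'\to A$ be a small extension, that is a surjection whose kernel $J$
satisfies $\mm_{A'}J=0$.

\begin{proposition}\label{lift}
Let $E_A$ be a deformation with a flag, and with a chart of parameter $c_z$ at
each $z\in Z$.

{\bf 1 --} Let $E_{A'}$ be any lifting of $E_A$. Then the flag lifts uniquely
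to $E_{A'}$. The charts also lift, and the parameters of the lifted charts are
uniquely determined.

{\bf 2 --} Any liftings $c'_z$ of the $c_z$ which satisfy \eqref{eq} are
obtained in this way from some $E_{A'}$.
\end{proposition}

\begin{proof}
{\bf 1 --} Locally on $U$, the group $1+\g\ot J$ acts transitively on the
liftings of the flag, with stabiliser $1+\p\ot J$. So these liftings form a
torsor under $\kn\ot J$ on $U$. Let $o\in H^1(U,\kn)\ot J$ be its class.

We will use the following remark. If the generator $(1,f)$ of the line in $V$
is replaced by $(1,f+\delta)$, with $\delta\in\ko\ot J$, then the flag moves by
$x^2\delta\cdot n_z$. Indeed the corresponding morphism $E_{m-1}\to E_m$ sends
$(x,y)$ to the image $x^2\delta$ of $(0,x\delta)$.

Lift the trivialisations, which is possible since $\Delta_z$ is Stein. Choose
arbitrary liftings $c'_z=(\alpha'_z,\beta'_z,\eta'_z)$ of the parameters, and
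put $\rho_z=\eta'_z(\eta'_z+\hbar)\in J$. The formulas of \ref{model} give
liftings of the flag on $x\neq0$ and on $y\neq0$. By \eqref{key},
\[f-g^{-1}=g^{-1}(gf-1)=-\frac{\rho_z}{x^3y}.\]
So these two liftings differ by $-\rho_zn_z/xy$, and the restriction of $o$ to
$\Delta_z^*$ is $\pm\,o_z\ot\rho_z$. By lemma \ref{lemobs}, $\rho_z=0$ for all
$z$, and $o=0$. Hence the flag lifts. The lifting is unique by \eqref{van}.

On $\Delta_z^*$ the lifted flag differs from $\Phi(c'_z)$ by a section of
$\kn\ot J$. This section extends to $\Delta_z$ by Hartogs' theorem. Changing
the lifted trivialisation modifies it by an arbitrary element of
$\im(\g(\Delta_z))\ot J$. Adding $(\delta\alpha,\delta\beta,\delta\eta)\in J^3$
to $c'_z$ preserves \eqref{eq}, and moves $\Phi(c'_z)$ by
\[(\delta\eta+x\,\delta\beta-y\,\delta\alpha)\,n_z .\]
By \eqref{dec}, there is exactly one value of $c'_z$ for which the difference
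can be made zero.

{\bf 2 --} Consider the local liftings of $E_A$ together with its flag which,
near each $z$, are isomorphic to the lifting given by the free module with the
flag $\Phi(c'_z)$. They exist near every point of $X$, and any two are locally
isomorphic. Their sheaf of automorphisms is $\p\ot J$. The obstruction to the
existence of a global one thus lies in $H^2(X,\p)\ot J$, which is zero by
\eqref{van}. Since $H^1(\Delta_z,\p)=0$, a global one is isomorphic to the
model on the whole of $\Delta_z$. So it has a lifted chart of parameter
$c'_z$.
\end{proof}

\subsection{The deformation ring}

The deformations of $E$ satisfy the conditions of Rim and Schlessinger, with
tangent space $H^1(\g)$. So there is a semi-universal formal deformation over
a complete local $\Lambda$-algebra $R$ \cite[Formal Deformation Theory]{sp}.
This algebra is $R_E$ or $R_E^\hbar$.

\begin{theorem}\label{ring}
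$R$ is a ring of formal power series over
\[R_0=\Lambda[[\alpha_z,\beta_z,\eta_z\ ;\ z\in Z]]\big/
\big(\eta_z(\eta_z+\hbar)\ ;\ z\in Z\big).\]
\end{theorem}

\begin{proof}
Apply proposition \ref{lift}, {\bf 1}, to the successive quotients
$R/\mm_R^n$. The semi-universal deformation acquires a flag and charts. Their
parameters $c=(c_z)$ define a morphism $R_0\to R$. We show that it is formally
smooth.

Let $A'\to A$ be a small extension, $u:R\to A$ a morphism, and $c'$ a lifting
of $u(c)$ to $A'$ satisfying \eqref{eq}. The deformation $E_A$ induced by $u$
has a flag, and charts of parameter $u(c)$. By proposition \ref{lift},
{\bf 2}, it has a lifting $E_{A'}$ with lifted charts of parameter $c'$. By
versality, this lifting of $E_A$ is induced by a lifting $u':R\to A'$ of $u$.
So it also has lifted charts of parameter $u'(c)$. By the uniqueness in
proposition \ref{lift}, {\bf 1}, we get $u'(c)=c'$. Thus $u'$ is a morphism of
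$R_0$-algebras.
\end{proof}

A general bundle of an admissible type satisfies the hypotheses of this
section. So we have proved theorem \ref{thC} and the first part of theorem
\ref{thB}.

\begin{corollary}\label{suff}
Let $\Lambda=\C$. The inverse image of $\km_\tau$ in $\Spf R_E$ is
$\Spf\,(R_E)_{\rm red}$. In particular the closure of $\km_\tau$ is an
irreducible component of $\km$.
\end{corollary}

\begin{proof}
The inverse image is a closed formal subscheme, because $\km_\tau\to\km$ is a
monomorphism. It is formally smooth, because $\km_\tau$ is smooth and the
deformation is versal. So it is contained in the reduced subscheme, which is
defined by $\eta_z=0$, $z\in Z$.

Conversely, when $\eta_z=\hbar=0$, the line of \ref{model} is spanned by
$(\xx,\yy)$. It extends across $z$, with quotient the ideal $(\xx,\yy)$, which
is flat over the base. So over the reduced subscheme the flag extends to a
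filtration on $X$ with flat quotients.
\end{proof}

This gives the second part of theorem \ref{thB}. For the statement on tangent
spaces, note that $F_j$ extends to a first order deformation of $E$ if and
only if its class maps to zero in $\Ext^1(F_j,E/F_j)$. The extensions are then
nested, since $\Hom(F_j,E/F_{j+1})=0$.

\subsubsection{The two branches at a point}
For $\eta=-\hbar$ we have $f=\xx^{-1}\yy$, so the line of \ref{model} is the
image of $w\mapsto(w\xx,w\yy)$. For $\eta=0$ it is the kernel of
$(u,v)\mapsto v\xx-u\yy$. On the commutative surface these two maps form the
Koszul complex of a point, and the two descriptions agree. After quantization
their composite is $-\hbar$, and one must choose between them. This choice,
made at each point of $Z$, gives the $2^\ell$ branches.

\section{Elementary modifications along multiple anticanonical curves}

\subsection{Destroying a filtration}

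For a sheaf $Q$, let $Q^\vee=R\HHom(Q,\ko_X)$. If $Q$ is torsion free, then
$Q^\vee\in\ka$.

\begin{proposition}\label{pair}
Let $P$, $Q$ be torsion free sheaves whose singular sets are disjoint from
each other and from $D$. Suppose that $W=P\ot Q$ is positive along $D$, and
that $H^1(W\ot K)\neq0$. Let
\[P\stackrel{\iota}{\lra}B\stackrel{q}{\lra}Q^\vee\stackrel{\xi}{\lra}P[1]\]
be any distinguished triangle. Then $B$ has a deformation over $\C[[t]]$ whose
Koda\"\i ra--Spencer class $e$ satisfies
\[q[1]\circ e\circ\iota\neq0\quad\text{in }\Ext^1(P,Q^\vee).\]
\end{proposition}

The deformations of $B$ may well be obstructed. The idea is to choose a
direction which is as divisible as possible by the equation $s$ of $D$.

\begin{proof}
For every $m$ we have
\[\Ext^1(Q^\vee,P(mD))=H^1(W(mD)),\qquad
\Ext^1(P(mD),Q^\vee)=H^1\big(W((m-1)D)\big)^* ,\]
the second by Serre duality. Since $D$ is ample, there is a largest integer
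$n$ such that $H^1(W((n-1)D))\neq0$, and $n\geq0$ by hypothesis. Choose a
non-zero $\theta\in\Ext^1(P(nD),Q^\vee)$. By \eqref{surj} and duality,
\[\theta\circ s^n\neq0\quad\text{in }\Ext^1(P,Q^\vee).\]

Let $T=P(nD)_{|nD}$, so that we have an exact sequence
\begin{equation}\label{seqT}
0\lra P\stackrel{s^n}{\lra}P(nD)\stackrel{p}{\lra}T\lra0
\end{equation}
(with $T=0$ if $n=0$). Since $H^1(W(nD))=0$, the class $\xi$ comes from a
morphism $\lambda:Q^\vee\to T$. So our triangle is the pull-back of
\eqref{seqT} by $\lambda$. In other words there is a distinguished triangle
\[B\stackrel{h}{\lra}G_0\stackrel{\pi}{\lra}T,\qquad G_0=P(nD)\oplus Q^\vee,
\quad\pi=(p,-\lambda),\]
in which $h\circ\iota=(s^n,0)$ and the second component of $h$ is $q$.

Deform $G_0$ to the extension $Q^\vee\to G_t\to P(nD)$ of class $t\theta$.
Near $D$ this is a family of vector bundles. On the multiple curve $nD$, the
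morphism $\pi$ is a surjection of vector bundles with kernel $Q^*_{|nD}$. The
obstructions to extending it to a locally free quotient of $G_{t|nD}$ lie in
\[H^1(nD,Q\ot T)=H^1\big(W(nD)_{|nD}\big).\]
This group is zero, because $W(nD)_{|nD}$ has a filtration with factors
$W(mD)_{|D}$, $1\leq m\leq n$. So the relative Quot scheme is smooth over the
$t$-line at $\pi$, and $\pi$ extends to $\pi_t:G_t\to T_t$ over $\C[[t]]$.

Define $B_t$ by a distinguished triangle $B_t\to G_t\to T_t$. It is a
deformation of $B$ to which $h$ extends. If $e_G$ is the
Koda\"\i ra--Spencer class of $G_t$, then $h[1]\circ e=e_G\circ h$. Hence
$q[1]\circ e\circ\iota=\pm\,\theta\circ s^n\neq0$.
\end{proof}

\subsection{A vanishing lemma}

The next lemma will show that some of the conditions (B) follow from others.

\begin{lemma}\label{prod}
Let $S=L\ot\ki_Y$, with $L$ a line bundle and $Y$ a finite set disjoint from
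$D$. Suppose that $H^1(S\ot K)=0$ and $H^0(S\ot K)\neq0$. Let $G$ be a torsion
free sheaf, locally free along $Y$ and generically generated by its global
sections, such that $H^1(G)=0$. Then $H^1(S\ot G)=0$.
\end{lemma}

\begin{proof}
Since $L\ot K$ is effective, $L\cdot D\geq D^2\geq1$. The exact sequence
$0\to S\ot K\to S\to L_{|D}\to0$ shows that $H^1(S)=0$, and that
$H^0(S)\to H^0(L_{|D})$ is surjective.

The base locus of $H^0(S)$ is finite. Indeed, if $L\cdot D\geq2$, then it does
not meet the ample curve $D$. If $L\cdot D=1$, then $L\ot K$ is effective of
degree 0, hence trivial. Then $Y=\emptyset$ and $S=\ko_X(D)$, and $D$ is an
irreducible curve which moves.

Choose an exact sequence $0\to\ko_X^r\to G\to T\to0$ with $T$ a torsion sheaf.
As $H^2(\ko_X)=0$, we have $H^1(T)=0$. A general section of $S$ gives a
morphism $T\to S\ot T$ whose cokernel has finite length, so $H^1(S\ot T)=0$.
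We conclude by the exact sequence $0\to S^r\to S\ot G\to S\ot T\to0$.
\end{proof}

\section{The irreducible components}

\subsection{Modified filtrations}\label{modif}

Let $E$ be an ordinary bundle of some type $\tau$. For $i\leq j$ put
$C_j=(E/F_j)^{**}$, and consider the complexes in degrees 0 and 1
\[F'_j=[E\to C_j],\qquad B_{ij}=[E/F_{i-1}\to C_j].\]
They belong to $\ka$. Their sheaves $\kh^0$ are $F_j$ and $F_j/F_{i-1}$, and
both have $\kh^1\simeq\ko_{Z_{j+1}}$. There are distinguished triangles
\begin{equation}\label{tri}
F_{i-1}\lra F'_j\lra B_{ij},\qquad F'_j\lra E\lra C_j .
\end{equation}
So $E$ has a filtration with factors
\begin{equation}\label{fil}
E_1,\ldots,E_{i-1},\ B_{ij},\ \ov E_{j+1},\ E_{j+2},\ldots,E_k .
\end{equation}

For every sheaf $G$ we have $\Hom(G,B_{ij})=\Hom(G,F_j/F_{i-1})$. If $G$ is
locally free along $Z_{j+1}$, then $\Ext^1(\ko_{Z_{j+1}},G)=0$, hence
\[\Hom(B_{ij},G)\subset\Hom(F_j/F_{i-1},G),\qquad
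\Hom(F'_j,G)\subset\Hom(F_j,G).\]
With \eqref{slope}, this shows that the filtration \eqref{fil} is ordered, and
that lemma \ref{lemext} applies to both triangles \eqref{tri}.

The numerical class of $B_{jj}$ is that of $E_j$ minus $\ell_{j+1}$ points,
and the class of $\ov E_{j+1}$ is that of $E_{j+1}$ plus $\ell_{j+1}$ points.
For a point $z$ we have $\chi(\ko_{\{z\}},G)=\chi(G,\ko_{\{z\}})=\rk(G)$. So
for $i=j$ the factors $G_a$ of \eqref{fil} satisfy
\begin{equation}\label{sum}
\sum_{a<b}\chi(G_a,G_b)=\epsilon(\tau)+\ell_{j+1}(r_j-1).
\end{equation}

Finally let $Q_j=(E/F_{j-1})^*/(E/F_j)^*$. The $Q_j$ are the factors of the
dual filtration of $E^*$. Dualising $0\to E_j\to E/F_{j-1}\to E/F_j\to0$ we
find
\[Q_j=\ov E_j^{\,*}\ot\ki_{Z_{j+1}},\]
provided that (A) holds. If $Z_j=\emptyset$, then $B_{jj}$ is a complex of
vector bundles, and $B_{jj}=Q_j^\vee$.

\subsection{Proof of theorem \ref{thA}}\label{main}

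By corollary \ref{suff}, every admissible type gives a component. Conversely,
by lemma \ref{lemcomp}, every component is the closure of some $\km_\tau$, and
we must prove that this $\tau$ is admissible. Let $E\in\km_\tau$ be general.
In particular $Z$ meets neither $D$ nor the finitely many $(-1)$-curves of
$X$. We know that $\epsilon(E)=\epsilon(\tau)$, and that the filtration of $E$
extends to every deformation of $E$ over $\C[[t]]$.

By \eqref{excess} and \eqref{sum}, $\ell_{j+1}(r_j-1)\leq0$ for all $j$. This
is condition (A).

We prove that $H^1(W_{ij}\ot K)=0$ by induction on $j-i$. There are three
cases.

\medskip

{\em The case $j=i+1$, $Z_j\neq\emptyset$ --} Then $r_i=r_j=1$. Let
$L=\ov E_i\ot\ov E_j^{\,*}$. The complex $B_{ij}$ is an extension of $B_{jj}$
by $E_i$, and
\[\chi(E_i,B_{jj})=\chi(L^*)-\ell_i-\ell_j-\ell_{j+1}=\chi(W_{ij}\ot K).\]
Apply \eqref{excess} to the filtration \eqref{fil}. By \eqref{sum} we get
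$\epsilon(E)\geq\epsilon(\tau)-\chi(W_{ij}\ot K)$. Hence
$\chi(W_{ij}\ot K)\geq0$.

Suppose that $H^1(W_{ij}\ot K)\neq0$. Since $H^2(W_{ij}\ot K)=H^0(L^*)^*=0$,
we have $H^0(W_{ij}\ot K)\neq0$. The points of $Z_{ij}$ are general, so they
impose independent conditions on $H^0(L\ot K)$. Hence $H^1(L\ot K)\neq0$.

Now $L\ot K$ is effective, so $L$ is big. By the Kawamata--Viehweg vanishing
theorem, $L$ is not nef. Let $\Gamma$ be an irreducible curve with
$L\cdot\Gamma<0$. The effective class $L\ot K$ is negative on $\Gamma$. So
$\Gamma^2<0$, $\Gamma$ is a $(-1)$-curve, and $L(-\Gamma)\ot K$ is effective.
In particular $L(-\Gamma)\cdot D>0$.

Put $B=F_j/F_{i-1}$ and $A=E_i(-\Gamma)\subset B$. The quotient $C=B/A$ is an
extension of $E_j$ by $E_{i|\Gamma}$. We have
$R\HHom(A,E_{i|\Gamma})=\ko_\Gamma(-1)$ and $\mu(A)>\mu(E_j)$. So
$\Hom(A,C)=\Hom(A,C\ot K)=0$, and lemma \ref{lemext} gives
\[\epsilon(B)\geq\chi(A,C)=\chi(E_i(-\Gamma),E_j)
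=\chi(E_i,E_j)-L\cdot\Gamma>\chi(E_i,E_j).\]
Apply \eqref{excess} to the ordered filtration of $E$ with factors
$E_1,\ldots,E_{i-1},B,E_{j+1},\ldots,E_k$. We get
$\epsilon(E)>\epsilon(\tau)$, a contradiction.

\medskip

{\em The case $j>i+1$, $Z_{i+1}\cup Z_j\neq\emptyset$ --} If
$Z_{i+1}\neq\emptyset$, put $Y'=Z_{i+1}$ and
\[S=E_i\ot\ov E_{i+1}^{\,*},\qquad G=\ov E_{i+1}\ot Q_j\ot K .\]
Otherwise put $Y'=Z_j$ and
\[S=\ov E_{j-1}\ot Q_j,\qquad G=E_i\ot\ov E_{j-1}^{\,*}\ot K .\]
In both situations $S$ has rank one by (A), and $S\ot G=W_{ij}\ot K$. The
sheaves $S$ and $G$ are locally free along $Y'$.

The sheaves $S\ot K\ot\ki_{Y'}$ and $G\ot\ki_{Y'}$ contain, with finite
colength, the sheaves $W_{i,i+1}\ot K$ and $W_{i+1,j}\ot K$ respectively in
the first situation, and $W_{j-1,j}\ot K$ and $W_{i,j-1}\ot K$ in the second.
By induction,
\[H^1(S\ot K\ot\ki_{Y'})=H^1(G\ot\ki_{Y'})=0 .\]
So $H^1(S\ot K)=H^1(G)=0$, and the sheaves $S\ot K$ and $G$ are generated by
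global sections at the points of $Y'$. Lemma \ref{prod} gives
$H^1(W_{ij}\ot K)=0$.

\medskip

{\em The case $Z_{i+1}=Z_j=\emptyset$ --} Here $j=i+1$ is allowed. We have
$W_{ij}=E_i\ot Q_j$. The sheaf $M=F_{j-1}/F_i$ is locally free (it is zero if
$j=i+1$), and $B_{ij}$ has a filtration with factors $E_i$, $M$, $Q_j^\vee$.

The bundle $M$ has a filtration with factors $E_a$, $i<a<j$, and $M^*$ has one
with factors $Q_a$, $i<a<j$. Because $Z_{i+1}=Z_j=\emptyset$, we have
$E_i\ot Q_a=W_{ia}$ and $E_a\ot Q_j=W_{aj}$ for all these $a$. By induction
and \eqref{surj}, $H^1(W_{ia})=H^1(W_{aj})=0$. Hence
\[\Ext^1(M,E_i)=H^1(E_i\ot M^*)=0,\qquad
\Ext^1(Q_j^\vee,M)=H^1(M\ot Q_j)=0 .\]
It follows that $B_{ij}\simeq M\oplus B$, where $B$ is an extension of
$Q_j^\vee$ by $E_i$. This decomposition is compatible with the natural
morphisms $\iota:E_i\to B_{ij}$ and $q:B_{ij}\to Q_j^\vee$.

Suppose that $H^1(W_{ij}\ot K)\neq0$. Deform $B$ by proposition \ref{pair},
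and keep $M$ constant. We get a deformation of $B_{ij}$ over $\C[[t]]$ whose
class $e$ satisfies $q[1]\circ e\circ\iota\neq0$. Let $u$ be the composite
$F_i\to E_i\to B_{ij}$. The map $\Ext^1(E_i,Q_j^\vee)\to\Ext^1(F_i,Q_j^\vee)$
is injective, since $\Hom(F_{i-1},Q_j^\vee)=\Hom(F_{i-1},E_j)=0$. So
\begin{equation}\label{nonzero}
q[1]\circ e\circ u\neq0 .
\end{equation}

Keep $F_{i-1}$ and $C_j$ constant. By lemma \ref{lemext}, {\bf 1}, the
deformation of $B_{ij}$ extends to deformations of the two triangles
\eqref{tri}. In particular we get a deformation of $E$ over $\C[[t]]$. The
subsheaf $F_i$ extends to it. The morphism from this extension to $C_j$ is
zero, because $\Hom(F_i,C_j)=0$. So $F_i\to F'_j$ extends to the deformations,
and hence so does $u$. Therefore $e\circ u=u[1]\circ e_{F_i}$. As
$q\circ u=0$, this contradicts \eqref{nonzero}.

\medskip

This completes the induction, and the proof of theorem \ref{thA}. \qed

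\subsection{Consequences and examples}

Put $A_\ell=\C[\eta_1,\ldots,\eta_\ell]/(\eta_1^2,\ldots,\eta_\ell^2)$.

\begin{corollary}\label{artin}
Let $A$ be a local Artin $\C$-algebra with residue field $\C$, and let
$r\geq2$. There is a vector bundle $E$ of rank $r$ on $X$ such that $R_E$ is a
ring of formal power series over $A$ if and only if $A\simeq A_\ell$ for some
$\ell\geq0$.
\end{corollary}

\begin{proof}
Take a type with $r$ factors $\ki_{Z_j}(m_jD)$, where $Z_2$ has $\ell$ points
and the other $Z_j$ are empty. It is admissible when the differences
$m_{j-1}-m_j$ are large. So $A_\ell$ occurs.

Conversely, suppose that $R_E$ is a power series ring over $A$. By Artin
approximation, a smooth chart of $\km$ at $E$ is \'etale locally isomorphic to
$\Spec(A)\times\mathbb A^n$. Applying theorems \ref{thA} and \ref{thB} at a
nearby general point, we get
$A[[t_1,\ldots,t_n]]\simeq A_\ell[[t'_1,\ldots,t'_n]]$ for some $\ell$. The
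$t'_a$ are coordinates modulo the nilradical, so they are also coordinates
over $A$. Dividing by them gives $A\simeq A_\ell$.
\end{proof}

\subsubsection{Factors of rank one}\label{rankone}
Suppose that $r_i=r_j=1$, and let $L=\ov E_i\ot\ov E_j^{\,*}$. Then (B) holds
for the pair $(i,j)$ if and only if one of the following is true:
\begin{enumerate}
\item[--] $L$ is nef and big, and $\#Z_{ij}\leq\chi(L\ot K)$;
\item[--] $Z_{ij}=\emptyset$ and $h^0(L\ot K)=\chi(L\ot K)=0$.
\end{enumerate}
Indeed, (B) means that $H^1(L\ot K)=0$ and $\#Z_{ij}\leq h^0(L\ot K)$. Suppose
that $L\ot K$ is effective. Then $L$ is big, and $H^1(L\ot K)=0$ if $L$ is
nef. If $L$ is not nef, take $\Gamma$ as in \ref{main}. Then
$H^2(L(-\Gamma)\ot K)=0$, so $H^1(L\ot K)$ surjects onto
$H^1((L\ot K)_{|\Gamma})\neq0$.

On $\PP_2$, with $\ov E_j=\ko(a_j)$, the condition reads
$\#Z_{ij}\leq\binom{a_i-a_j-1}2$. If all the factors have rank one, the
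conditions for $j=i+1$ are the inequalities \eqref{ineq}. They imply the
others, since $\binom{d-1}2+\binom{d'-1}2\leq\binom{d+d'-1}2$ for
$d,d'\geq1$.

\subsubsection{Ranks 2 and 3 on the plane}
By \eqref{ineq}, the stack of bundles of rank 2 on $\PP_2$ with $c_1=0$ and
given $c_2$ has components of arbitrarily large multiplicity. Rank 3 behaves
differently.

\begin{corollary}
If $c_1^2\leq3c_2$, the stack of vector bundles of rank $3$ on $\PP_2$ with
Chern classes $c_1$, $c_2$ is generically reduced.
\end{corollary}

\begin{proof}
By (A), an admissible type of rank 3 with $\ell=\ell(\tau)>0$ has three
factors of rank one. Put $d=a_1-a_2$ and $d'=a_2-a_3$. By \eqref{ineq},
$\ell<\min(d,d')^2/2$. Hence $c_1^2-3c_2=d^2+dd'+d'^2-3\ell>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ar} Artamkin, I.V. {\em Deforming torsion-free sheaves on an
algebraic surface.} Math. USSR Izv. 36 (1991), 449--485.

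\bibitem{ch} Calaque, D., Halbout, G. {\em Weak quantization of Poisson
structures.} J. Geom. Phys. 61 (2011), 1401--1414.

\bibitem{chk} Coskun, I., Huizenga, J., Kopper, J. {\em The cohomology of
general tensor products of vector bundles on $\PP^2$.} arXiv:2008.10695.

\bibitem{cbs} Crawley-Boevey, W., Schr\"oer, J. {\em Irreducible components of
varieties of modules.} J. Reine Angew. Math. 553 (2002), 201--220.

\bibitem{dr} Dr\'ezet, J.-M. {\em Non-reduced moduli spaces of sheaves on
multiple curves.} arXiv:1705.10634.

\bibitem{dlp} Dr\'ezet, J.-M., Le Potier, J. {\em Fibr\'es stables et fibr\'es
exceptionnels sur $\PP_2$.} Ann. Sci. \'Ec. Norm. Sup. 18 (1985), 193--243.

\bibitem{hl} Hirschowitz, A., Laszlo, Y. {\em Fibr\'es g\'en\'eriques sur le
plan projectif.} Math. Ann. 297 (1993), 85--102.

\bibitem{ko} Kuleshov, S.A., Orlov, D.O. {\em Exceptional sheaves on del Pezzo
surfaces.} Russian Acad. Sci. Izv. Math. 44 (1995), 479--513.

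\bibitem{li} Lieblich, M. {\em Moduli of complexes on a proper morphism.} J.
Algebraic Geom. 15 (2006), 175--206.

\bibitem{mi} Mizuno, Y. {\em Classifying the irreducible components of moduli
stacks of torsion free sheaves on K3 surfaces and an application to
Brill--Noether theory.} arXiv:2011.07521.

\bibitem{mn} Mukai, S., Nasu, H. {\em Obstructions to deforming curves on a
3-fold, I.} J. Algebraic Geom. 18 (2009), 691--709.

\bibitem{ns} Nevins, T.A., Stafford, J.T. {\em Sklyanin algebras and Hilbert
schemes of points.} Adv. Math. 210 (2007), 405--478.

\bibitem{sp} {\em The Stacks Project.} \url{https://stacks.math.columbia.edu}.

\bibitem{st} Str\o mme, S.A. {\em Deforming rank 2 vector bundles on $\PP^2$.}
Math. Ann. 263 (1983), 385--396.

\bibitem{va} Vakil, R. {\em Murphy's law in algebraic geometry: badly-behaved
deformation spaces.} Invent. Math. 164 (2006), 569--590.

\bibitem{wa1} Walter, C.H. {\em Components of the stack of torsion-free
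sheaves of rank 2 on ruled surfaces.} arXiv:alg-geom/9312011.

\bibitem{wa2} Walter, C.H. {\em On the Harder--Narasimhan filtration for
coherent sheaves on $\PP^2$: I.} arXiv:alg-geom/9312010.

\end{thebibliography}

\end{document}
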